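\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\h}{\hbar}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Spectral uniqueness for generic potentials]{Spectral uniqueness for generic perturbations of the harmonic oscillator and of the Laplacian on the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a generic smooth potential on the round two-sphere is determined, up to an isometry, by the spectrum of its Schr\"odinger operator. In every dimension $n\geq 2$ we prove the same for the semiclassical spectrum of the perturbed harmonic oscillator, and for that of a Schr\"odinger operator on $\bbR^n$ or on a closed manifold. Genericity is meant in the sense of Baire. The competing potential need not be generic, and no symmetry or analyticity is assumed.
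\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{GUW1}, \cite{GUW2} and \cite{GUW3}, Guillemin, Uribe and Wang studied perturbations of quantum hamiltonians with periodic classical flow. From the spectrum they extracted heat invariants, band invariants and, under a perfect Morse hypothesis, a quantum Birkhoff canonical form. Behind this work lies the question of whether the spectrum determines the perturbing potential itself. We will prove that generically it does. More precisely, for each of the operators
\[
\Delta_{S^2}+V,\qquad \h^2\Delta+|x|^2+\h^2V,\qquad \h^2\Delta+V,
\]
\emph{there is a residual set of smooth potentials $V$ such that every smooth potential isospectral to $V$ is the pull-back of $V$ by an isometry} (Theorems \ref{sphere}, \ref{oscillator} and \ref{wells}). The first statement concerns a single spectrum. The other two concern the semiclassical spectrum modulo $O(\h^\infty)$, in any dimension $n\geq2$.

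In section 2 we will set up the three problems and show that the trace invariants determine the high Sobolev norms of a potential to leading order. This refines the estimates by which Br\"uning \cite{Br} and Donnelly \cite{Do} proved compactness of isospectral sets.

The main new step is in \S 3. Suppose that the potentials having an unwanted isospectral partner are dense in an open set. Then we can add to one of them a small wave of high frequency and still find such a partner. By \S 2, the partner has no more energy at that frequency than we have put in. Now take an invariant that responds linearly to the wave, and shape the wave so that the response is as large as its energy allows. The partner must produce the same response, so it must be at least as sensitive as the original potential. This gives an inequality between local expressions that are not a priori spectral invariants.

In \S 4 we will turn these inequalities into equalities, and pass by induction from the distribution of the values of a function to the function itself. This settles the case of $\h^2\Delta+V$. For this operator uniqueness among smooth potentials was known in dimension one (\cite{CV}, \cite{GW}) and for a class of radial potentials (\cite{DHV}). The other higher dimensional results recover the Taylor series at a minimum under symmetry assumptions (\cite{GU}, \cite{He}). The most recent, due to Wei \cite{Wei}, treats generic wells in the plane with one axis of symmetry.

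In \S 5 we will treat the sphere, where the problem goes back to Weinstein \cite{We} and Guillemin \cite{Gu}. As far as we know, uniqueness had been established only for special classes of potentials, notably zonal ones (\cite{Gur}, \cite{Ca}). Weinstein's band invariant and \S 4 give the even part of $V$. The odd part comes from a second difference of heat invariants.

In \S 6 we will treat the oscillator. Here \cite{GUW2} determines generic potentials in two dimensions that are analytic and even in each variable, and we remove all three restrictions. In \S 7 we add a short application to the magnetic Laplacian considered in \cite{GUW3}.

Our residual sets are not explicit. The theorems therefore say nothing about any one given potential, and they do not contain the results on analytic potentials just quoted.

\section{The trace invariants}

Throughout, $n\geq2$, $\Delta$ is the nonnegative Laplacian, and potentials are real and smooth. We will work in three settings:
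\begin{itemize}
\item[(W)] $P=\h^2\Delta+V$ on $M$, where either $M$ is a closed connected Riemannian $n$-manifold, or $M=\bbR^n$ and $V\to+\infty$ at infinity.
\item[(O)] $P=\h^2\Delta+|x|^2+\h^2V$ on $M=\bbR^n$, where $V\geq -C(1+|x|^2)$ for some $C$.
\item[(S)] $P=\Delta+V$ on the unit sphere $M=S^2$.
\end{itemize}
In each case the potentials form an open subset of $C^\infty(M)$ in the Whitney topology, hence a Baire space (\cite[Ch.~II]{GG}). A property is \emph{generic} if it holds outside a countable union of nowhere dense sets.

Objects attached to a second potential $\tilde V$ will carry a tilde. In (S), $V$ and $\tilde V$ are \emph{isospectral} if $P$ and $\tilde P$ have the same eigenvalues with multiplicities. In (W) and (O) we only require that
\[
\tr f(P)-\tr f(\tilde P)=O(\h^\infty)\qquad\text{for all } f\in C_0^\infty(\bbR).
\]
We put $\varrho=V$ in (W), $\varrho=|x|^2$ in (O) and $\varrho=0$ in (S). The sublevel sets of $\varrho$ are compact.

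We recall two standard expansions. On a closed manifold (\cite{Gi}),
\begin{equation}\label{heat}
e^{-t(\Delta+V)}(x,x)\sim(4\pi t)^{-n/2}e^{-tV}\sum_{j\geq0}\sum_{l=0}^{2j}t^j(-t)^lP_{j,l}.
\end{equation}
Here $P_{0,0}=1$, and $P_{j,l}$ is a universal sum of contractions $T*\nabla^{a_1}V*\cdots*\nabla^{a_l}V$ with all $a_i\geq1$. The tensor $T$ is a polynomial in the metric, the curvature and its covariant derivatives. The total number of derivatives is $2j$, the curvature counting as two. Put
\[
I_j(V;G)=\sum_l\int_M G^{(l)}(V)\,P_{j,l}\,dx .
\]
Then in (W)
\begin{equation}\label{semi}
\tr f(P)\sim(2\pi\h)^{-n}\sum_j(-\h^2)^jI_j(V;F^{(j)}),\qquad F(y)=\int_{\bbR^n}f(|\xi|^2+y)\,d\xi .
\end{equation}
For the existence of this expansion see \cite{DS}, \cite[Ch.~14]{Zw} and \cite{GW}; by Agmon estimates the growth of $V$ plays no role. Its form follows from the fact that (\ref{heat}) and (\ref{semi}) are computed from the same resolvent parametrix. A term $q(x)\xi^\alpha(|\xi|^2+V-z)^{-i-1}$ contributes a multiple of $qF^{(i-|\alpha|/2)}(V)$, and the coefficients are identified by formally taking $f$ to be an exponential.

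The map $f\mapsto F$ is a bijection of the space of smooth functions vanishing near $+\infty$, because its square is a multiple of $n$-fold integration. Values of $f$ near $-\infty$ are irrelevant. Hence $I_j(V;G)$ is a spectral invariant in (W) for every smooth $G$ vanishing near $+\infty$.

In (O) we substitute $\varrho+\h^2V$ for $V$ in (\ref{semi}), which is uniform in parameters, and obtain
\begin{equation}\label{Bj}
\tr f(P)\sim(2\pi\h)^{-n}\sum_j(-\h^2)^jB_j(V;F^{(j)}).
\end{equation}
The part of degree $d$ in $V$ of the spectral invariant $B_j(V;\chi)$ is $(-1)^d$ times the Taylor term of degree $d$ of $V\mapsto I_{j-d}(\varrho+V;G)$ at $V=0$, where $G^{(d)}=\chi$.

In (S) the coefficient of $t^{j+2}$ in $4\pi t\tr e^{-tP}$ is the spectral invariant
\begin{equation}\label{Hj}
H_j(V)=\sum_{d=0}^{j+2}I_{j+2-d}\big(V;(-y)^d/d!\big).
\end{equation}

Fix $E\geq4$ and a smooth nonincreasing function $\theta$, equal to $1$ on $(-\infty,E-1]$ and to $0$ on $[E,\infty)$. For an integer $m$, put
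\[
\zeta=\theta(\varrho),\qquad [V]_j=\Big(\int\zeta^m|\nabla^jV|^2\Big)^{1/2}.
\]
We call $V$ \emph{$\Lambda$-bounded} if the set $\{\varrho\leq E\}$ lies in the ball of radius $\Lambda$ about a fixed point, and $|V|+|\nabla V|\leq\Lambda$ on this set. Every potential is $\Lambda$-bounded for large $\Lambda$. The rest of this section is devoted to the following estimate.

\begin{proposition}\label{apriori}
Let $j\geq2$ and let $m$ be large enough, depending on $j$. There is a constant $C$ such that any two isospectral $\Lambda$-bounded potentials satisfy $[\tilde V]_j\leq C(1+[V]_j)$ and, for $a,b\geq1$ with $a+b=j$,
\[
\Big|\int\tilde\zeta^m\Delta^a\tilde V\,\Delta^b\tilde V-\int\zeta^m\Delta^aV\,\Delta^bV\Big|\leq C(1+[V]_j)^{2-\frac1{j-1}}.
\]
\end{proposition}

We first isolate the leading part of $I_j$.

\begin{lemma}\label{normal}
Let $j\geq1$ and $c_j=\frac{(-1)^j\,j!}{2\,(2j+1)!}$. Then $I_j(V;G)-c_j\int G''(V)|\nabla^jV|^2$ is a universal sum of integrals $\int G^{(l)}(V)\,T*\nabla^{a_1}V*\cdots*\nabla^{a_l}V$, of the same kind as above, in which all $a_i\geq1$ and
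\begin{equation}\label{lower}
\textstyle\sum a_i<2j,\qquad\text{or else}\qquad\sum a_i=2j\ \text{ and }\ l\geq3 .
\end{equation}
\end{lemma}

\begin{proof}
The terms violating (\ref{lower}) contain no curvature and have $l=1$ or $l=2$. One integration by parts reduces the first case to the second. Commuting derivatives produces terms satisfying (\ref{lower}), so we are left with the integrals
\[
\int G''(V)\av{\nabla^c\Delta^aV,\nabla^c\Delta^bV},\qquad a+b+c=j.
\]
Integration by parts replaces $(a,c)$ by $(a-1,c+1)$, and likewise for $b$. The errors are commutators and terms in which $G''(V)$ is differentiated, and the latter have $l=3$. This proves the lemma with some constant $c_j$.

To find $c_j$ we use a flat torus. By Duhamel's formula, the part of $(4\pi t)^{n/2}\tr e^{-t(\Delta+V)}$ quadratic in $V$ is asymptotic to
\[
\frac{t^2}2\int_0^1\av{e^{-t\tau(1-\tau)\Delta}V,V}_{L^2}\,d\tau .
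\]
Hence $c_j=\frac{(-1)^j}{2\,j!}\int_0^1\tau^j(1-\tau)^jd\tau$, which is the stated value.
\end{proof}

Now let $G''=\theta^m$, with $G=0$ on $[E,\infty)$. By a \emph{remainder} we mean a finite sum of integrals
\[
\int G^{(i)}(\varrho)\,T(x,V)*\nabla^{a_1}V*\cdots*\nabla^{a_l}V
\]
with $T$ smooth and with positive orders $a_1,\dots,a_l$ satisfying (\ref{lower}). The next lemma is a weighted form of Hamilton's interpolation argument, \cite[\S12]{Ha}.

\begin{lemma}\label{interp}
Let $j\geq2$. For large $m$, a remainder is bounded by $C(1+[V]_j)^{2-1/(j-1)}$ on $\Lambda$-bounded potentials.
\end{lemma}

\begin{proof}
Put $J=j-1$. Moving a derivative off a factor of order $>j$ preserves (\ref{lower}), so we may assume that all orders are at most $j$. Then $\sum(a_i-1)\leq2J-1$. The coefficients are bounded by $C\zeta^{m-K}$, with $K\geq1$ independent of $m$. We take $m\geq2JK$.

We use $L^p$ norms for the measure $\zeta^mdx$, which has bounded mass. Note that $\zeta^{-K}$ is bounded in $L^{2J}$ and that $|\nabla\zeta|\leq C$. For $0\leq a\leq J$ let $b_a=\|\nabla^{a+1}V\|_{2J/a}$, so that $b_0\leq\Lambda$ and $b_J=[V]_j$. For $0<a<J$ and $p=2J/a$, integration by parts gives
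\[
b_a^p\leq C\int\zeta^m|\nabla^aV|\,|\nabla^{a+1}V|^{p-2}\big(|\nabla^{a+2}V|+\zeta^{-1}|\nabla^{a+1}V|\big).
\]
By H\"older's inequality, $b_a^2\leq Cb_{a-1}(b_{a+1}+b_a)$. The sums $S_a=1+b_0+\cdots+b_a$ therefore satisfy $S_a^2\leq CS_{a-1}S_{a+1}$, whence $S_a\leq CS_J^{a/J}$. Since $S_J=S_{J-1}+b_J$, we also get $S_J\leq C(1+b_J)$. A last application of H\"older's inequality bounds each term of the remainder by
\[
C\,\|\zeta^{-K}\|_{2J}\prod_i b_{a_i-1}\leq C(1+b_J)^{(2J-1)/J}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
In each setting there is a spectral invariant equal to $c_j[V]_j^2$ plus a remainder. In (W) it is $I_j(V;G)$, by Lemma \ref{normal}. In (O) it is $B_{j+2}(V;G'')$, and in (S) it is $H_j(V)$. Indeed, in these two cases the terms linear in $V$ can be freed of derivatives, and the terms of degree $\geq3$ have at most $2j-2$ derivatives. The quadratic terms are described by Lemma \ref{normal}; in (O), those arising from a term with $l\geq3$ have spent at least one derivative on $\varrho$.

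Lemma \ref{interp} now gives
\[
\big|[\tilde V]_j^2-[V]_j^2\big|\leq C(1+[V]_j+[\tilde V]_j)^{2-1/(j-1)},
\]
and the first assertion follows. So does the second, because by the proof of Lemma \ref{normal} the difference $\int\zeta^m\Delta^aV\Delta^bV-[V]_j^2$ is a remainder.
\end{proof}

\section{Oscillatory perturbations}

We attach to each potential a function $v$ on a Riemannian manifold $X$. In (W) and (O) we take $X=M$ and $v=V$. In (S) we let $X=\mathbb{RP}^2$ be the space of great circles, with $\varrho=0$, and we let $v=RV$ be the mean of $V$ over great circles.

The Funk transform $R$ multiplies the spherical harmonics of degree $\ell$ by the value $r_\ell$ at $0$ of the Legendre polynomial. For odd $\ell$ we have $r_\ell=0$. For even $\ell$ we have $r_\ell\neq0$ and $r_\ell^2\sim2/(\pi\ell)$. Thus $R$ is an isomorphism from the even functions in $H^a(S^2)$ onto $H^{a+1/2}(X)$.

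A \emph{local quantity} is an expression $q[v](x)=q(j^kv(x))$, with $q$ a smooth function on a jet bundle of $X$. We will consider functionals
\begin{equation}\label{JN}
J_N(v)=\int_Xe^{-\ii N\phi[v]}\sum_lN^lq_l[v]\,dx,
\end{equation}
where $\phi$ and the finitely many $q_l$ are local quantities and $\phi$ is real. We assume that $\varrho$ is bounded above on the union $\Sigma$ of the supports of the $q_l$, and we choose $E$ so that $\varrho\leq E-4$ on $\Sigma$. Integrating by parts, we can write the differential of $J_N$ as
\[
dJ_N(v)\,w=\int_Xe^{-\ii N\phi[v]}\sum_{l\leq d}N^l\sigma_l[v]\,w\,dx,
\]
with local quantities $\sigma_l$ supported in $\Sigma$. We assume that $\sigma=\sigma_d$ is real, and call it the \emph{symbol} of $J_N$. We fix $k$ so large that all these quantities, and $\nabla\phi$, depend only on the $k$-jet. We call $v$ \emph{nonstationary} if $\nabla\phi[v]\neq0$ wherever $j^kv\in\Sigma$.

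Given a continuous function $h:(0,\infty)\to(0,\infty)$, put
\[
A(v)=\int_X\sigma[v]^2\,h\big(|\nabla\phi[v]|^2\big)\,dx .
\]
Our aim in this section is the following inequality.

\begin{proposition}\label{key}
For generic $V$ the following holds. If $\tilde V$ is isospectral to $V$, if $v$ and $\tilde v$ are nonstationary, and if $J_N(\tilde v)=J_N(v)$ for all $N$, then $A(v)\leq A(\tilde v)$.
\end{proposition}

The first lemma bounds the high frequency energy of an isospectral partner.

\begin{lemma}\label{energy}
Let $s\geq n+2$ be an integer and $p(t)$ a real polynomial divisible by $t^s$. Let $V_N,\tilde V_N$ be pairs of isospectral $\Lambda$-bounded potentials such that
\begin{equation}\label{wave}
v_N=v+N^{-s}a\cos(N\psi)+O(N^{-\infty})\qquad\text{in }C^\infty_{\rm loc}(X),
\end{equation}
where $v,a,\psi$ are fixed smooth real functions. Put
\[
y_N=N^sp(\Delta/N^2)v_N,\qquad\tilde y_N=N^sp(\Delta/N^2)\tilde v_N.
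\]
Then $\tilde v_N$ is bounded in $C^{s-n}$ on $\{\tilde\varrho_N\leq E-2\}$, and for large $m$
\begin{equation}\label{energyineq}
\int\tilde\zeta_N^m\,\tilde y_N^2\leq\int\zeta_N^m\,y_N^2+o(1).
\end{equation}
\end{lemma}

\begin{proof}
In (W) and (O) we have $[V_N]_j=O(1+N^{j-s})$. By Proposition \ref{apriori}, $\tilde V_N$ is bounded in $H^s$ on $\{\tilde\varrho_N\leq E-1\}$. This set contains a ball of fixed radius about each point of $\{\tilde\varrho_N\leq E-2\}$, so the Sobolev inequality gives the first claim. The two integrals in (\ref{energyineq}) are the same linear combination of the expressions $N^{2s-2j}\int\zeta^m\Delta^bV\Delta^{j-b}V$, with $b,j-b\geq s$, evaluated at $\tilde V_N$ and at $V_N$. By Proposition \ref{apriori} they differ by $o(1)$.

In (S) we have $[V_N]_j=O(1+N^{j+1/2-s})$, provided that the odd part of $V_N$ is bounded in $C^\infty$; we regard this as part of the hypothesis (\ref{wave}). Hence $\tilde V_N$ is bounded in $H^{s-1}$, and $\tilde v_N$ is bounded in $H^{s-1/2}\subset C^{s-2}$. Let $V_{N,\ell}$ be the component of $V_N$ of degree $\ell$, and put
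\[
\tau_N=N^{2s-1}\sum_\ell t_\ell^{\,s}\,\|V_{N,\ell}\|^2\,\delta_{t_\ell},\qquad t_\ell=\ell(\ell+1)/N^2 .
\]
The $i$-th moment of this measure is $N^{2s-1-2j}\int V_N\Delta^jV_N$, with $j=s+i$. By Proposition \ref{apriori}, the moments of $\tau_N-\tilde\tau_N$ tend to zero. By (\ref{wave}), $\limsup\int t^id\tau_N\leq C^{i+1}$. Along any subsequence on which all moments converge, the limits are thus the moments of a unique measure. It follows that $\int F\,d\tau_N-\int F\,d\tilde\tau_N\to0$ for every continuous $F$ of polynomial growth on $[0,\infty)$.

Take $F(t)=p(t)^2t^{-s-1/2}$. Up to a fixed factor, $\int\tilde y_N^2$ equals $N^{2s}\sum p(t_\ell)^2r_\ell^2\|\tilde V_{N,\ell}\|^2$, and each fixed $\ell$ contributes $o(1)$. The asymptotics of $r_\ell$ give
\[
\int\tilde y_N^2\leq c\int F\,d\tilde\tau_N+o(1),\qquad\int y_N^2=c\int F\,d\tau_N+o(1),
\]
with the same constant $c$. The first is only an inequality because $R$ discards the odd part of $\tilde V_N$, whereas the odd part of $V_N$ contributes $o(1)$.
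\end{proof}

The second lemma shows that $J_N$ responds linearly at frequency $N$. Fix a Riemannian distance on the jet bundle. We call $f\in C^\infty(X)$ \emph{$\Lambda$-nonstationary} if $\Lambda^{-1}\leq|\nabla\phi[f]|^2\leq\Lambda$ at those points of $\{\varrho[f]\leq E\}$ where $j^kf$ is within distance $1/\Lambda$ of $\Sigma$. By compactness, every nonstationary $v$ has this property for large $\Lambda$.

\begin{lemma}\label{linear}
Let $s$ be large, depending only on the functional $J_N$. Let $p$ be a real polynomial with $p(0)=0$ and with no zero in $[1/(2\Lambda),2\Lambda]$. Let $f_N$ be $\Lambda$-nonstationary functions such that the sets $X_N=\{\varrho[f_N]<E-3\}$ lie in a fixed compact set and $z_N=N^sp(\Delta/N^2)f_N$ is bounded in $L^2(X_N)$. Suppose that real functions $U_N$ satisfy, on $X_N$,
\begin{equation}\label{smooth}
\|U_N\|_{C^{k+i}}=O(N^{2i/3})\quad(i\geq0),\qquad\|f_N-U_N\|_{C^k}=O(N^{-2(s-n-k)/3}).
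\end{equation}
Put $\phi_N=\phi[U_N]$ and $b_N=\sigma[U_N]/p(|\nabla\phi_N|^2)$. Then
\begin{gather*}
N^{s-d}J_N(f_N)=\int_{X_N} b_Ne^{-\ii N\phi_N}z_N+o(1),\\
\int_{X_N} b_N^2\cos^2(N\phi_N)=\frac12\int_{X_N} b_N^2+o(1).
\end{gather*}
\end{lemma}

\begin{proof}
For large $N$ the set $\Sigma_N=\{x\in X_N: j^kU_N(x)\in\Sigma\}$ is compact, and on it $1/(2\Lambda)\leq|\nabla\phi_N|^2\leq2\Lambda$. Let $\calS$ be the space of sequences $c=(c_N)$ with $\supp c_N\subset\Sigma_N$ and $\|c_N\|_{C^i}=O(N^{2i/3})$ for all $i$. It contains $q_l[U_N]$ and $\sigma_l[U_N]$, and $\nabla\phi_N$ obeys the same bounds. Therefore, for $c\in\calS$,
\[
e^{\ii N\phi_N}p(\Delta/N^2)\big(ce^{-\ii N\phi_N}\big)\in p(|\nabla\phi_N|^2)\,c+N^{-1/3}\calS .
\]
Given $c\in\calS$ and $K>0$, a finite Neumann series produces $c'\in c/p(|\nabla\phi_N|^2)+N^{-1/3}\calS$ such that, for every smooth $g$,
\begin{equation}\label{parts}
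\int ce^{-\ii N\phi_N}g=\int c'e^{-\ii N\phi_N}\,p(\Delta/N^2)g+O\big(N^{-K}\sup\nolimits_{\Sigma_N}|g|\big).
\end{equation}
Taking $g=1$ gives $\int ce^{-\ii N\phi_N}=O(N^{-\infty})$. The same argument, with $p(t)=t$, applies to the phase $2\phi_N$ and proves the second assertion.

By Taylor's formula there is $d'$, depending only on the functional, such that
\[
J_N(f_N)=J_N(U_N)+N^d\int ce^{-\ii N\phi_N}(f_N-U_N)+O\big(N^{d'-4(s-n-k)/3}\big),
\]
where all integrals are over $X_N$ and $c\in\sigma[U_N]+N^{-1}\calS$. Since $4/3>1$, the error is $o(N^{d-s})$ when $s$ is large. By what we have just seen, $J_N(U_N)$ and $\int cU_Ne^{-\ii N\phi_N}$ are $O(N^{-\infty})$. The first assertion now follows from (\ref{parts}) with $g=f_N$ and $K>s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For an integer $\Lambda$, let $\calZ_\Lambda$ be the set of potentials $V$ that have an isospectral $\tilde V$ with the following properties: $V$ and $\tilde V$ are $\Lambda$-bounded, $v$ and $\tilde v$ are $\Lambda$-nonstationary, $J_N(\tilde v)=J_N(v)$ for all $N$, and
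\begin{equation}\label{bad}
A(v)>(1+1/\Lambda)\,A(\tilde v).
\end{equation}
Every exception to the proposition lies in some $\calZ_\Lambda$. It suffices to show that $\calZ_\Lambda$ is nowhere dense.

Suppose that it is dense in a nonempty open set $\mathcal O$, and fix $V\in\mathcal O\cap\calZ_\Lambda$. Note that $A(v)>0$. Choose $s$ so large that the two lemmas apply, and that $V+w\in\mathcal O$ whenever $w$ is supported in $\{\varrho\leq E\}$ and small in $C^{s-1}$. (In (S), read $V+R^{-1}w$ for $V+w$, with $R^{-1}w$ even.) Choose $\kappa>1$ with $\kappa^2<1+1/\Lambda$. By the Weierstrass theorem there is a real polynomial $p$, divisible by $t^s$, such that
\[
\kappa^{-1}\leq p^2h\leq\kappa\qquad\text{on }[1/(2\Lambda),2\Lambda].
\]
Put
\[
\psi=\phi[v],\qquad b=\frac{\sigma[v]}{p(|\nabla\psi|^2)},\qquad a=\frac{b}{p(|\nabla\psi|^2)} .
\]
For large $N$ the potential $V+N^{-s}a\cos(N\psi)$ lies in $\mathcal O$. By density we can approximate it by $V_N\in\calZ_\Lambda$ with an error $O(N^{-\infty})$ in $C^\infty_{\rm loc}$, so that (\ref{wave}) holds. Let $\tilde V_N$ be a partner of $V_N$ as in the definition of $\calZ_\Lambda$.

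Since $t^s$ divides $p$, we have $y_N=b\cos(N\psi)+O(1/N)$ on compact sets. Lemma \ref{energy}, and Lemma \ref{linear} with $f_N=v_N$ and $U_N=v$, give
\begin{equation}\label{oneside}
\int\tilde\zeta_N^m\tilde y_N^2\leq\frac12\int b^2+o(1),\qquad
N^{s-d}\operatorname{Re}J_N(v_N)=\frac12\int b^2+o(1).
\end{equation}
Next, mollify $\tilde v_N$ in charts at scale $N^{-2/3}$, using a compactly supported kernel whose moments of orders $1,\dots,s$ vanish. By the $C^{s-n}$ bound of Lemma \ref{energy}, the result $U_N$ satisfies (\ref{smooth}) with $f_N=\tilde v_N$. Let $b_N$ be the corresponding amplitude. Lemma \ref{linear} and the Cauchy--Schwarz inequality give
\[
N^{s-d}\operatorname{Re}J_N(\tilde v_N)\leq\Big(\frac12\int b_N^2\Big)^{1/2}\Big(\frac12\int b^2\Big)^{1/2}+o(1).
\]
As $J_N(\tilde v_N)=J_N(v_N)$, comparison with (\ref{oneside}) yields $\int b^2\leq\liminf\int b_N^2$. By the choice of $p$, and since $U_N-\tilde v_N\to0$ in $C^k$,
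\[
A(v)\leq\kappa^2\liminf A(\tilde v_N)\leq\frac{\kappa^2}{1+1/\Lambda}\lim A(v_N)<A(v).
\]
This is a contradiction.
\end{proof}

\section{From a push-forward measure to an isometry}

This section applies to all three settings. Its purpose is to prove the following theorem.

\begin{theorem}\label{engine}
For generic $V$ the following holds. If $\tilde V$ is isospectral to $V$ and
\begin{equation}\tag{D}
(\tilde\varrho,\tilde v)_*dx=(\varrho,v)_*dx,
\end{equation}
then there is an isometry $\Psi$ of $X$ with $\tilde v=v\circ\Psi$ and $\tilde\varrho=\varrho\circ\Psi$.
\end{theorem}

Let $\Xi=\nabla v$, regarded as a derivation, and put
\[
u_k=\Xi^kv,\qquad\bu_k=(\varrho,u_0,\dots,u_k):X\to\bbR^{k+2},\qquad\mu_k=(\bu_k)_*dx .
\]
The maps $\bu_k$ are proper. We have $u_1=|\nabla v|^2$ and $u_{k+1}=\av{\nabla v,\nabla u_k}$. By induction, $u_k$ depends on the $k$-jet of $v$, and its linearization is
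\begin{equation}\label{linu}
w\mapsto\kappa_k\,\Xi^kw+(\text{an operator of order}<k)\,w,
\end{equation}
with $\kappa_0=1$ and $\kappa_k=2$ for $k\geq1$. We begin with an embedding lemma in the manner of Takens \cite{Ta}.

\begin{lemma}\label{embed}
For generic $V$, the function $v$ is Morse, $\bu_{2n}$ is injective, and $du_0,\dots,du_{2n}$ span the cotangent space at every noncritical point of $v$.
\end{lemma}

\begin{proof}
The map $V\mapsto v$ is continuous and open, so it is enough to consider generic $v$. Such a function is Morse with distinct critical values. Then $(u_0,u_1)$ separates each critical point from all other points.

Let $x$ be noncritical. By (\ref{linu}), a variation $w=O(\operatorname{dist}(\cdot,x)^i)$ does not change $u_0(x),\dots,u_{i-1}(x)$, and it changes $u_i(x)$ by $\kappa_i\Xi^iw(x)$ to first order. Variations vanishing to one more order act in the same triangular way on the numbers $du_i(e)$, for a unit vector $e$ at $x$. Hence the two vectors
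\[
\big(u_i(x)-u_i(x')\big)_{0\leq i\leq2n},\qquad\big(du_i(e)\big)_{0\leq i\leq2n}
\]
in $\bbR^{2n+1}$ depend submersively on $v$, for $x'\neq x$. The pairs $(x,x')$ and the vectors $e$ form manifolds of dimensions $2n$ and $2n-1$. By parametric transversality, neither vector vanishes anywhere when $v$ is generic.
\end{proof}

For $\eta\in\mathbb Q^{k+1}$ with $\eta_k\neq0$, put $\phi=\sum_{i=0}^k\eta_iu_i$ and
\[
\nu=(\bu_k,|\nabla\phi|^2)_*\big((\Xi\phi)^{2k}dx\big).
\]
Given $V$ and $\tilde V$, let $\Omega\subset\bbR^{k+2}$ be the complement of the closed set $\bu_k(\{d\phi=0\})\cup\tilde\bu_k(\{d\tilde\phi=0\})$.

\begin{lemma}\label{ineq}
For generic $V$, every isospectral $\tilde V$, and all $k$ and $\eta$, the equality $\mu_k=\tilde\mu_k$ implies that $\nu\leq\tilde\nu$ on $\Omega\times\bbR$.
\end{lemma}

\begin{proof}
For real $\chi\in C_0^\infty(\bbR^{k+2})$, the functional $\int\chi(\bu_k)e^{-\ii N\phi}dx$ depends only on $\mu_k$. By (\ref{linu}), a nonzero constant multiple of it has symbol $\chi(\bu_k)(\Xi\phi)^k$, with $d=k+1$. If $\supp\chi\subset\Omega$, then $v$ and $\tilde v$ are nonstationary, and the conclusion of Proposition \ref{key} reads
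\[
\int\chi(y)^2h(t)\,d\nu(y,t)\leq\int\chi(y)^2h(t)\,d\tilde\nu(y,t).
\]
We apply the proposition to all $k$ and $\eta$, and to countably many $h$ and $\chi$. We take the $h$ dense for locally uniform convergence. We take the $\chi$ so that they approximate uniformly each continuous compactly supported function, with supports in any given neighborhood of its support. The inequality then extends to all nonnegative continuous functions with compact support in $\Omega\times(0,\infty)$. Over $\Omega$ both measures are carried by $t>0$.
\end{proof}

Two Radon measures on $\Omega\times\bbR$ that are ordered, and that project to the same Radon measure on $\Omega$, are equal. This is how the inequalities become equalities.

\begin{proposition}\label{allk}
For generic $V$, every isospectral $\tilde V$ satisfying {\rm(D)} has $\tilde\mu_k=\mu_k$ for all $k$.
\end{proposition}

\begin{proof}
Let $V$ be as in the two lemmas. Condition (D) says that $\mu_0=\tilde\mu_0$. For $k=0$ and $\phi=v$ we have $\nu=\mu_1$, so $\mu_1=\tilde\mu_1$ on $\Omega\times\bbR$. The critical values of $v$ and $\tilde v$ form a null set by Sard's theorem, and its preimage under the Morse function $v$ is null. Hence $\Omega$ has full $\mu_0$-measure, and $\mu_1=\tilde\mu_1$.

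Suppose that $\mu_k=\tilde\mu_k$ for some $k\geq1$. Take $\phi=u_0+\epsilon u_k$ with $\epsilon\neq0$ rational, so that
\[
\Xi\phi=u_1+\epsilon u_{k+1},\qquad|\nabla\phi|^2=u_1+2\epsilon u_{k+1}+\epsilon^2|\nabla u_k|^2 .
\]
Let $y_1$ be the coordinate on $\bbR^{k+2}$ corresponding to $u_1$, and let $\Theta(y,t)\geq0$ be continuous with compact support in $\{y_1>0\}$. For small $\epsilon$ the first formula shows that the support of $\Theta$ lies over $\Omega$. Test Lemma \ref{ineq} against $\Theta(y,(t-y_1)/2\epsilon)$ and let $\epsilon\to0$. We get
\[
\int u_1^{2k}\,\Theta(\bu_k,u_{k+1})\,dx\leq\int\tilde u_1^{2k}\,\Theta(\tilde\bu_k,\tilde u_{k+1})\,dx .
\]
Thus $\mu_{k+1}\leq\tilde\mu_{k+1}$ on $\{y_1>0\}$. Both measures project to $\mu_k$, which is carried by $\{y_1>0\}$. So they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{engine}]
Take $k=2n$. The support of $\mu_k$ is the image of $\bu_k$, and $\bu_k$ is a homeomorphism onto it. Since $\tilde\mu_k=\mu_k$, the map
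\[
\Psi=\bu_k^{-1}\circ\tilde\bu_k:X\to X
\]
is well defined, continuous and onto, and $\Psi_*dx=dx$. From $\tilde\mu_{k+1}=\mu_{k+1}$ we get $\tilde\bu_{k+1}=\bu_{k+1}\circ\Psi$. If $C$ and $\tilde C$ are the critical sets of $v$ and $\tilde v$, then $\tilde C=\Psi^{-1}(C)$, which is a null set. By Lemma \ref{embed}, $\Psi$ is smooth off $\tilde C$.

For each $\eta$ we have $\Xi\phi=\sum\eta_iu_{i+1}$, so $\tilde\Xi\tilde\phi=(\Xi\phi)\circ\Psi$. Hence $\nu$ and $\tilde\nu$ have the same projection to $\bbR^{k+2}$, and by Lemma \ref{ineq} they agree over $\Omega$. Suppose that $\tilde\Xi\tilde\phi(x)\neq0$. Then $\tilde\bu_k(x)\in\Omega$, and the point $(\tilde\bu_k(x),|\nabla\tilde\phi|^2(x))$ is in the support of $\tilde\nu$, hence in that of $\nu$. As $\bu_k$ is injective, this means that
\[
|d(\phi\circ\Psi)|(x)=|d\phi|(\Psi(x)).
\]
For fixed $x\notin\tilde C$ this holds for a dense set of $\eta$. Since the $du_i$ span, $\Psi:X\setminus\tilde C\to X\setminus C$ is a local isometry. It is injective, for otherwise two disjoint small balls would be mapped isometrically onto one ball, contrary to $\Psi_*dx=dx$.

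The set $C$ is discrete and $n\geq2$, so removing $C$ does not change distances. The inverse map $X\setminus C\to X$ is therefore $1$-Lipschitz, and it extends to $X$. By density the extension is inverse to $\Psi$. Thus $\Psi$ is a homeomorphism, $\tilde C$ is discrete, and $\Psi$ is $1$-Lipschitz as well. So $\Psi$ is an isometry.
\end{proof}

In (W), condition (D) is supplied by the invariant $I_0(V;G)=\int G(V)\,dx$. We have therefore obtained:

\begin{theorem}\label{wells}
Let $M$ be $\bbR^n$ or a closed connected Riemannian manifold, of dimension $n\geq2$. For generic $V$ as in {\rm(W)}, every $\tilde V$ as in {\rm(W)} that is isospectral to $V$ equals $V\circ\Psi$ for some isometry $\Psi$ of $M$.
\end{theorem}

\begin{remark}
The word ``generic'' cannot be omitted. There are non-isometric smooth potentials on the line that are isospectral modulo $O(\h^\infty)$ (\cite[\S4]{GW}, \cite{GH}), and one can add to them a positive quadratic form in further variables.
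\end{remark}

\section{Perturbations of $\Delta_{S^2}$ by potentials}

In this section we prove:

\begin{theorem}\label{sphere}
For generic $V\in C^\infty(S^2)$ the following holds. If $\tilde V\in C^\infty(S^2)$ and $\Delta+\tilde V$ has the same spectrum as $\Delta+V$, then $\tilde V=V\circ\Psi$ for some $\Psi\in O(3)$.
\end{theorem}

Write $V=V^++V^-$ for the decomposition into even and odd parts. Theorem \ref{engine} will give $V^+$. For $V^-$ we need a separate inequality.

\begin{proposition}\label{odd}
For generic $V$, every isospectral $\tilde V$ with $\tilde V^+=V^+$ satisfies $R\big((\tilde V^-)^2\big)\leq R\big((V^-)^2\big)$.
\end{proposition}

The proof requires more terms of the heat invariants. By a \emph{monomial} of degree $d$ we mean the integral over $S^2$ of a complete metric contraction of $\nabla^{a_1}f_1\otimes\cdots\otimes\nabla^{a_d}f_d$, with $a_i\geq0$. The sum $\sum a_i$ is even. We define the \emph{order} of the monomial to be $\sum a_i$, lowered by one if at least three of the $a_i$ are positive. Since $c_{j-1}/c_j=-(4j+2)$, formula (\ref{Hj}) and Lemma \ref{normal} give, for $j\geq3$,
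\begin{multline}\label{three}
\frac{H_j(V)}{c_j}=\int|\nabla^jV|^2+(4j+2)\int V|\nabla^{j-1}V|^2\\
+(8j^2-2)\int V^2|\nabla^{j-2}V|^2+\cdots.
\end{multline}
The dots stand for terms of degree $\leq1$ in $V$ and for \emph{minor} monomials. By these we mean monomials of degree $2$ and order $\leq2j-2$, of degree $3$ and order $\leq2j-3$, or of degree $\geq4$ and order $\leq2j-5$.

We say that a sequence $f_N$ has \emph{class $\alpha$} if $\|\nabla^af_N\|_\infty=O(1+N^{a-1})$ for all $a$, and $\|\nabla^af_N\|_2=O(N^{a-\alpha})$ for all large $a$.

\begin{lemma}\label{mono}
Given finitely many such sequences, there is $\vartheta<1$ with the following property. Every monomial in them of degree $\geq2$ and order $\leq L$ is
\[
O\big(N^{L-\alpha_1-\alpha_2}+N^{\vartheta(L+1)}\big),
\]
where $\alpha_1,\alpha_2$ are the two smallest classes among its factors, counted with multiplicity.
\end{lemma}

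\begin{proof}
Arrange the factors so that $a_1\geq a_2\geq\cdots$. As long as $a_1\geq a_2+2$, move a derivative off the first factor. This lowers $\sum a_i^2$ and does not raise the order, so we may assume that $a_1\leq a_2+1$. Let the $L^2$ bounds hold for $a\geq a_*\geq1$. If $a_2\geq a_*$, estimate the first two factors in $L^2$ and the others in $L^\infty$. Otherwise all $a_i\leq a_*$, and the $L^\infty$ bounds give the claim with $\vartheta=1-1/a_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{odd}]
Fix an integer $\Lambda$ and a great circle $\gamma$ from a countable dense set. Let $\calZ$ be the set of $\Lambda$-bounded $V$ that have a $\Lambda$-bounded isospectral $\tilde V$ with $\tilde V^+=V^+$ and
\begin{equation}\label{bad2}
R\big((\tilde V^-)^2\big)(\gamma)\geq R\big((V^-)^2\big)(\gamma)+1/\Lambda .
\end{equation}
It suffices to show that $\calZ$ is nowhere dense. Suppose that it is dense in a neighborhood of some $V$.

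Let $\ell\to\infty$ through even values and put $N^2=\ell(\ell+1)$. In coordinates in which $\gamma$ is the equator, let $e_N$ be the $L^2$-normalized multiple of $\operatorname{Re}(x_1+\ii x_2)^\ell$. Then $e_N$ is even, $\Delta e_N=N^2e_N$, and $e_N^2dx$ converges weakly to normalized arc length on $\gamma$. If $s\geq3$ is large enough, there are $V_N\in\calZ$ with
\[
V_N=V+N^{-s}e_N+O(N^{-\infty})\qquad\text{in }C^\infty .
\]
Let $\tilde V_N$ be their partners and $W$ the common even part. By Proposition \ref{apriori} and the inclusion $H^2\subset L^\infty$, both $W$ and $\tilde V_N^-$ have class $s$. The sequence $V_N^-$ is bounded in $C^\infty$, so it has every class.

For odd $Z$ put $D_j(Z)=\big(H_j(W+Z)-H_j(W)\big)/c_j$. Then
\begin{equation}\label{Deq}
D_j(\tilde V_N^-)=D_j(V_N^-).
\end{equation}
The antipodal map is an isometry, so $D_j(Z)$ consists of monomials with a positive even number of factors $Z$. From now on $j$ is so large that the term $N^{\vartheta(L+1)}$ in Lemma \ref{mono} is negligible.

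\emph{Step 1: $\tilde V_N^-$ has class $s+3/2$.} Suppose that $Z$ has class $\alpha\in[s,s+2]$. By (\ref{three}) and Lemma \ref{mono},
\[
D_j(Z)=\|\nabla^jZ\|_2^2+O(N^{2j-2-s-\alpha}).
\]
In view of (\ref{Deq}), if $\tilde V_N^-$ has class $\alpha$, then it has class $(\alpha+s+2)/2$. We apply this twice, starting from $\alpha=s$.

\emph{Step 2: the leading part of $D_j$.} Let $Z$ have class $s+3/2$. We compute modulo $o(N^{2j-4-2s})$. By Lemma \ref{mono} all minor monomials in $D_j(Z)$ are negligible. In particular, we may replace $\int|\nabla^jZ|^2$ by $\int Z\Delta^jZ$.

The cubic integral in (\ref{three}) contributes $\int W|\nabla^{j-1}Z|^2$, which is negligible, and $2\int Z\av{\nabla^{j-1}Z,\nabla^{j-1}W}$. Up to minor monomials, the latter equals
\[
\int Z^2\Delta^{j-1}W=N^{2j-2-s}\int Z^2e_N+O(1).
\]

In the quartic integral, the terms containing $\nabla^{j-2}Z$ are negligible by the Cauchy--Schwarz inequality. There remains $\int Z^2|\nabla^{j-2}W|^2$. Since $Z$ is bounded in $C^1$, integration by parts and commutation of derivatives give
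\[
\int Z^2|\nabla^ie_N|^2=N^2\int Z^2|\nabla^{i-1}e_N|^2+O(N^{2i-1}),
\]
so this term reduces to $N^{2j-4-2s}\int Z^2e_N^2$. With $Q=\Delta/N^2$ we have shown that
\begin{multline*}
N^{2s+4-2j}D_j(Z)=N^{2s+4}\int Z\,Q^jZ+(4j+2)N^{s+2}\int Z^2e_N\\
+(8j^2-2)\int Z^2e_N^2+o(1).
\end{multline*}

\emph{Step 3: the second difference.} Take the second difference of this expression over the indices $j,j+1,j+2$. The middle term is affine in $j$ and drops out. What is left is
\[
N^{2s+4}\int Z\,Q^j(Q-1)^2Z+16\int Z^2e_N^2+o(1).
\]
The first term is nonnegative for $Z=\tilde V_N^-$, and it tends to zero for $Z=V_N^-$. So (\ref{Deq}) gives
\[
\int(\tilde V_N^-)^2e_N^2\leq\int(V_N^-)^2e_N^2+o(1).
\]
The convergence of $e_N^2dx$ is uniform on bounded subsets of $C^1$. The last inequality therefore contradicts (\ref{bad2}) for $V_N$ and $\tilde V_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
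The eigenvalues of $\Delta+V$ form clusters $k(k+1)+\lambda_{k,i}$, $1\leq i\leq2k+1$. Weinstein's theorem \cite{We} states that, as $k\to\infty$, the distribution of the shifts $\lambda_{k,i}$ converges to the push-forward under $RV$ of the normalized measure on $X$. So (D) holds for every isospectral $\tilde V$.

Every isometry of $\mathbb{RP}^2$ is induced by a rotation, and $R$ is equivariant and injective on even functions. By Theorem \ref{engine} we may thus assume, after rotating $\tilde V$, that $\tilde V^+=V^+$. The first heat invariants determine $\int V$ and $\int V^2$, hence $\int(\tilde V^-)^2=\int(V^-)^2$. The two sides of the inequality in Proposition \ref{odd} therefore have the same integral, and so they are equal. The squares are even functions, and we conclude that
\[
(\tilde V^-)^2=(V^-)^2 .
\]
For $V$ in an open dense set, $0$ is a regular value of $V^-$, as one sees by adding linear functions and using Sard's theorem. Then $\tilde V^-=qV^-$ with $q$ smooth and $q^2=1$. Hence $q$ is constant, and $\tilde V(x)$ equals $V(x)$ or $V(-x)$.
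\end{proof}

\begin{remark}
We used the surjectivity of $R$ to place an arbitrary wave on $X$. This fails on $S^n$ for $n\geq3$, and we make no claim about a single spectrum there.
\end{remark}

\section{Perturbations of the harmonic oscillator}

We now turn to the setting (O).

\begin{theorem}\label{oscillator}
Let $n\geq2$. For generic $V$ as in {\rm(O)}, every $\tilde V$ as in {\rm(O)} that is isospectral to $V$ equals $V\circ\Psi$ for some $\Psi\in O(n)$.
\end{theorem}

Here (D) is not among the known invariants, and we will derive it from Proposition \ref{key}. Let $r=|x|$ and $D=r\partial_r$, and let $L$ be the Laplacian of $S^{n-1}$, acting in the angular variables. For a local quantity $q$ on $\bbR^n\setminus\{0\}$, let $\av q(r)$ be the mean of $q[V]$ over the sphere of radius $r$.

We call an expression in $V$ a \emph{generic invariant} if, for generic $V$, it takes the same value at all potentials isospectral to $V$. Consider a functional
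\[
\mathcal F(V;\chi)=\sum_i\int\chi^{(i)}(\varrho)\,q_i[V]\,dx,\qquad\chi\in C_0^\infty(0,\infty),
\]
with finitely many real $q_i$. Its $L^2$ gradient in $V$ has the form $\sum_{i\leq d}\chi^{(i)}(\varrho)\sigma_i[V]$. If $\mathcal F(V;\cdot)$ is a generic invariant, we say that $\sigma_d$ is an \emph{admissible symbol}. Admissible symbols form a vector space, because $d$ can be raised by replacing $\chi$ with a derivative.

\begin{lemma}\label{pairing}
If $\sigma$ and $\tau$ are admissible and $\av{\sigma^2}$ is a generic invariant, then so is $\av{\sigma\tau}$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ have symbol $\sigma+\lambda\tau$, with $\lambda\in\mathbb Q$. For real $\psi\in C_0^\infty(0,\infty)$, take $\chi(y)=\ii^d\psi(y)e^{-\ii Ny}$. This gives a functional of the form (\ref{JN}), with phase $\varrho$ and symbol $\psi(\varrho)(\sigma+\lambda\tau)$, for which every potential is nonstationary. Apply Proposition \ref{key} with $h=1$ and countably many $\psi$. For generic $V$ and isospectral $\tilde V$ we get
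\[
\av{(\sigma+\lambda\tau)^2}\leq\av{(\tilde\sigma+\lambda\tilde\tau)^2}
\]
for all $r$ and $\lambda$. Equality holds at $\lambda=0$, so the coefficients of $\lambda$ agree.
\end{proof}

In the next proof we use a change of parameter in Mehler's formula that is taken from \cite{GUW1}.

\begin{lemma}\label{radial}
For every $i\geq0$, $D^iV$ is admissible.
\end{lemma}

\begin{proof}
The gradients of the $B_j$ are universal differential polynomials, so we may compute them for $V\in C_0^\infty$. Let $\beta>0$, $\omega^2=\beta/t$ and $H=\Delta+\omega^2\varrho+V$. The expansion (\ref{Bj}), with $f(y)=e^{-\beta y}$ and $\h^2=t/\beta$, reads
\[
(4\pi t)^{n/2}\tr e^{-tH}\sim\sum_jt^jB_j(V;e^{-\beta y}).
\]
The gradient of the left side is $-t(4\pi t)^{n/2}e^{-tH}(x,x)$. Put $z=\omega t$ and $\alpha=\omega\tanh z$. By the Mehler and Feynman--Kac formulas (\cite{Si}), this gradient equals $(2z/\sinh2z)^{n/2}$ times
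\begin{equation}\label{FK}
-t\,e^{-\alpha\varrho}\;\mathbb E\exp\Big(-t\int_0^1V\big(g(\tau)x+\sqrt t\,b_\tau\big)d\tau\Big),\qquad g(\tau)=\frac{\cosh(z(2\tau-1))}{\cosh z}.
\end{equation}
Here $b_\tau$ is a centered Gaussian process whose covariance is independent of $x$ and analytic in $z^2$.

Since $t\alpha=z\tanh z$, the quantity $z^2=t\beta$ is a power series in $t\alpha$ with leading term $t\alpha$. Expanding in $t$ at fixed $\alpha$, we can write
\[
(\sinh2z/2z)^{n/2}e^{-\beta y}=\sum_lt^lK_l\,e^{-\alpha y},
\]
where the $K_l$ are differential operators in $y$ with polynomial coefficients, independent of $\alpha$. The functionals $B_j^\sharp(V;\chi)=\sum_lB_{j-l}(V;K_l\chi)$ are spectral invariants, and the gradient of $\sum t^jB^\sharp_j(V;e^{-\alpha y})$ is the expansion of (\ref{FK}).

As a formal series in the two variables $t$ and $t\alpha$, (\ref{FK}) equals
\[
e^{-\alpha\varrho}\Big(-t+t^2\int_0^1e^{(\log g(\tau))D}V\,d\tau+\text{terms divisible by }t^3\Big),
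\]
and $\log g(\tau)=-2\tau(1-\tau)\,t\alpha+O((t\alpha)^2)$. So the gradient of $B^\sharp_{i+2}(V;e^{-\alpha y})$ is $e^{-\alpha\varrho}$ times a polynomial of degree $i$ in $\alpha$. Its top coefficient is $\pi_i(D)V$, where $\pi_i$ is a polynomial of degree exactly $i$. Thus every $\pi_i(D)V$ is admissible, and the lemma follows by taking linear combinations.
\end{proof}

\begin{proposition}\label{moments}
For every $p\geq1$, $\av{V^p}$ is a generic invariant.
\end{proposition}

\begin{proof}
The functionals $B_j$ are $O(n)$-invariant, and the invariant differential operators on $S^{n-1}$ are the polynomials in $L$. Hence, in polar coordinates, the linear terms of $B_j$ involve only the means $\av{D^iV}$. The quadratic terms with at most $a$ derivatives involve only the $\av{D^iV\cdot L^bD^lV}$ with $i+l+2b\leq a$. The cubic terms with at most one derivative involve only $\av{V^3}$ and its derivative. Note also that if $\av q$ is a generic invariant, then so is $D\av q=\av{Dq}$.

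From $B_1$ and $B_2$ we obtain the invariants $\av V$ and $\av{V^2}$ of \cite{GUW1}. By the two lemmas, all $\av{V\,D^lV}$ are generic invariants. Applying $D$ repeatedly, we get the same for all $\av{D^iV\,D^lV}$. By the two lemmas again,
\begin{equation}\label{star}
\av{\tau\,D^iV}\text{ is a generic invariant whenever }\tau\text{ is admissible.}
\end{equation}

This allows us to separate degrees. Suppose that $\av q$ is a generic invariant, where $q=\sum q_d$, each $q_d$ is homogeneous of degree $d$ in $V$, and no radial derivatives occur. The gradient of $\int\chi(\varrho)q$ is $\chi(\varrho)\tau$ with $\tau$ admissible, and $\av{\tau V}=\sum d\av{q_d}$. Iterating, we find that each $\av{q_d}$ is a generic invariant.

By Lemma \ref{normal}, and modulo the invariants already found, $B_3$ gives
\[
\big\langle\tfrac1{12}r^{-2}\,V\,LV+\tfrac16V^3\big\rangle .
\]
So $\av{V\,LV}$ and $\av{V^3}$ are generic invariants, and $LV$ and $V^2$ are admissible. By (\ref{star}) we obtain $\av{LV\,D^iV}$ and $\av{V^2D^iV}$. Applying $D$, we obtain all $\av{D^iV\cdot LD^lV}$, and also
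\[
2\av{V(DV)^2}=D\av{V^2DV}-\av{V^2D^2V}.
\]
Modulo these invariants, $B_4$ gives
\[
\big\langle\tfrac1{120}r^{-4}(LV)^2+\tfrac1{24}r^{-2}\,V^2LV+\tfrac1{24}V^4\big\rangle .
\]
Hence $\av{V^4}$ is a generic invariant, and Lemma \ref{pairing} applies with $\sigma=V^2$. If $\av{V^p}$ is a generic invariant, then $V^{p-1}$ is admissible, and so $\av{V^{p+1}}$ is a generic invariant. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oscillator}]
The moments $\av{V^p}$ determine the distribution of $V$ on each sphere. By Proposition \ref{moments}, condition (D) holds for generic $V$ and every isospectral $\tilde V$. The isometry given by Theorem \ref{engine} preserves $|x|^2$, so it lies in $O(n)$.
\end{proof}

\section{The magnetic Laplacian}

As in \cite[\S7.2]{GUW3}, let $\Delta_k$ be the Laplacian of the invariant connection on the line bundle of degree $k$ over $S^2$.

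\begin{theorem}
For generic $V\in C^\infty(S^2)$ the following holds. If $\Delta_k+\tilde V/k$ and $\Delta_k+V/k$ have the same spectrum for every $k\geq1$, then $\tilde V=V\circ\Psi$ for some $\Psi\in O(3)$.
\end{theorem}

\begin{proof}
Take $X=S^2$, $v=V$ and $\varrho=0$. The heat kernel of $\Delta_1+V$ has an expansion (\ref{heat}) in which $T$ also involves the curvature of the bundle. So Proposition \ref{apriori} holds, with the proof given for (S). Lemma \ref{energy} holds with the proof given for (W), and the rest of \S 3 and \S 4 is unchanged.

It remains to check (D). The lowest eigenvalue of $\Delta_k$ has multiplicity $k+1$ and is followed by a gap of length $k+2$. By first order perturbation theory, $k$ times the shifts in the lowest cluster are, up to $o(1)$, the eigenvalues of the Toeplitz operator with symbol $V$. By the Szeg\"o limit theorem (\cite[\S13]{BG}), their distribution converges to the push-forward under $V$ of normalized area. Theorem \ref{engine} now applies.
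\end{proof}

\begin{thebibliography}{GUW3}

\bibitem[BG]{BG} L. Boutet de Monvel and V. Guillemin, \emph{The spectral theory of Toeplitz operators}, Ann. of Math. Studies 99, Princeton, 1981.

\bibitem[Br]{Br} J. Br\"uning, On the compactness of isospectral potentials, \emph{Comm. Partial Differential Equations} 9 (1984), 687--698.

\bibitem[Ca]{Ca} R. Carlson, A Borg--Levinson theorem for Bessel operators, \emph{Pacific J. Math.} 177 (1997), 1--26.

\bibitem[CV]{CV} Y. Colin de Verdi\`ere, A semi-classical inverse problem II: reconstruction of the potential, arXiv:0802.1643.

\bibitem[DHV]{DHV} K. Datchev, H. Hezari and I. Ventura, Spectral uniqueness of radial semiclassical Schr\"odinger operators, arXiv:1010.4835.

\bibitem[DS]{DS} M. Dimassi and J. Sj\"ostrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge University Press, 1999.

\bibitem[Do]{Do} H. Donnelly, Compactness of isospectral potentials, \emph{Trans. Amer. Math. Soc.} 357 (2005), 1717--1730.

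\bibitem[Gi]{Gi} P. Gilkey, \emph{Asymptotic formulae in spectral geometry}, Chapman and Hall/CRC, 2004.

\bibitem[GG]{GG} M. Golubitsky and V. Guillemin, \emph{Stable mappings and their singularities}, Springer, 1973.

\bibitem[Gu]{Gu} V. Guillemin, Some spectral results for the Laplace operator with potential on the $n$-sphere, \emph{Adv. Math.} 27 (1978), 273--286.

\bibitem[GH]{GH} V. Guillemin and H. Hezari, A Fulling--Kuchment theorem for the 1D harmonic oscillator, \emph{Inverse Problems} 28 (2012), 045009.

\bibitem[GU]{GU} V. Guillemin and A. Uribe, Some inverse spectral results for semi-classical Schr\"odinger operators, arXiv:math/0509290.

\bibitem[GUW1]{GUW1} V. Guillemin, A. Uribe and Z. Wang, A semiclassical heat trace expansion for the perturbed harmonic oscillator, arXiv:1107.2960.

\bibitem[GUW2]{GUW2} V. Guillemin, A. Uribe and Z. Wang, Band invariants for perturbations of the harmonic oscillator, arXiv:1109.0567.

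\bibitem[GUW3]{GUW3} V. Guillemin, A. Uribe and Z. Wang, Canonical forms for perturbations of the harmonic oscillator, arXiv preprint, July 2013.

\bibitem[GW]{GW} V. Guillemin and Z. Wang, Semiclassical spectral invariants for Schr\"odinger operators, \emph{J. Differential Geom.} 91 (2012), 103--128.

\bibitem[Gur]{Gur} D. Gurarie, Zonal Schr\"odinger operators on the $n$-sphere: inverse spectral problem and rigidity, \emph{Comm. Math. Phys.} 131 (1990), 571--603.

\bibitem[Ha]{Ha} R. Hamilton, Three-manifolds with positive Ricci curvature, \emph{J. Differential Geom.} 17 (1982), 255--306.

\bibitem[He]{He} H. Hezari, Inverse spectral problems for Schr\"odinger operators, arXiv:0801.3283.

\bibitem[Si]{Si} B. Simon, \emph{Functional integration and quantum physics}, Academic Press, 1979.

\bibitem[Ta]{Ta} F. Takens, Detecting strange attractors in turbulence, Lecture Notes in Math. 898, Springer, 1981, 366--381.

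\bibitem[Wei]{Wei} Q. Wei, Generic spectral determination of semiclassical Schr\"odinger operators with $\mathbb Z_2$-symmetry, arXiv:2608.11111.

\bibitem[We]{We} A. Weinstein, Asymptotics of eigenvalue clusters for the Laplacian plus a potential, \emph{Duke Math. J.} 44 (1977), 883--892.

\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
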